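\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\HH}{\mathscr H}
\newcommand{\hs}{\mathrm H^s}
\newcommand{\LL}{\mathcal L}
\newcommand{\e}{\varepsilon}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\Int}{\operatorname{int}}

\title[Droplets in the long-range Ising model]{Shrinking droplets in the zero temperature long-range Ising model and flows by powers of the fractional mean curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the zero temperature Glauber dynamics of the Ising model on $\Z^d$, $d\ge2$, with couplings $|x-y|^{-d-s}$. In the plane, a droplet of size $n$ has been predicted to disappear in time $n^{4/3}$, whatever the value of $s>0$. We prove that the exponent is $\frac{2d}{d+1}$ for $s\ge1$ and $\frac{d(1+s)}{d+s}$ for $s<1$, so that the predicted exponent is correct exactly when $s\ge 1$. For $s<1$ we also find the scaling limit, in every dimension: convex droplets move with normal velocity proportional to the power $\frac{d-1}{d+s}$ of their $s$-fractional mean curvature.
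\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

At low temperature, the interfaces of a ferromagnet are expected to move by curvature. For short-range interactions this leads to the Lifshitz law: a droplet of size $n$ survives for a time of order $n^2$. For the nearest neighbor Ising model at zero temperature, the law and the scaling limit of convex droplets are known in the plane \cite{lst}. The law was proved up to logarithms for $d=3$ in \cite{cmst}, and the corresponding upper bound for $d\ge4$ in \cite{la}. For couplings $|x-y|^{-d-s}$ with $s<1$, the exponent $2$ is expected to become $1+s$ \cite{br}. This is the scaling of the fractional mean curvature flow, which is the limit of threshold dynamics in the continuum \cite{cs,cnr}.

The long-range lattice model at zero temperature behaves differently. On the basis of simulations and of heuristic arguments for single domains, Agrawal, Corberi, Lippiello, Politi and Puri \cite{aclpp} predicted that in the plane the dynamic exponent is $4/3$, independently of $s$. Christiansen, Majumder and Janke \cite{cmj} found the same value numerically. We are not aware of a rigorous determination of the exponent for any $s>0$ and $d\ge2$.

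Here we solve this problem for single droplets, in all dimensions. Let $\tau_n$ be the lifetime of a droplet occupying $nK$, where $K$ is a convex body. We prove that, in probability,
\begin{equation}\label{exponent}
\frac{\log\tau_n}{\log n}\to z:=
\begin{cases}
\dfrac{d(1+s)}{d+s}&\text{if }0<s<1,\\[8pt]
\dfrac{2d}{d+1}&\text{if }s\ge1.
\end{cases}
\end{equation}
In the plane, $z=4/3$ for $s\ge1$, whereas $z=\frac{2+2s}{2+s}<\frac43$ for $s<1$. For $s>1$ we determine $\tau_n$ up to constant factors (Theorem \ref{larges}). For $s<1$ we determine the whole evolution (Theorem \ref{main}): after dividing space by $n$ and time by $n^z$, the droplet converges to the flow with inner normal velocity
\begin{equation}\label{flow}
V=c\,(\hs)^\alpha,\qquad \alpha:=\frac{d-1}{d+s},
\end{equation}
where $\hs$ is the $s$-fractional mean curvature and $c=c(d,s)\in(0,\infty)$. Notice that $z=1+s\alpha$, and that the limit is isotropic, although the model lives on a lattice.

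Our strategy comes from the stability theorem of Cesaroni, De Luca, Novaga and Ponsiglione \cite{cdnp}, which is set in the framework of \cite{cmp}. It states that monotone and translation invariant nonlocal flows converge, provided that balls move with uniformly controlled speed and that the curvatures converge along converging sets. The local field of the Ising model is a monotone and translation invariant nonlocal curvature, and in Section \ref{secaxioms} we prove the required estimate on balls. However, this curvature does not converge on smooth sets. Heuristically, a site at depth $w$ below a flat interface is held in place by the lattice vectors in a slab of width $w$. These typically exert a force of order $w^{1/\alpha}$, and balancing it with the fractional curvature gives \eqref{flow}. But the force depends wildly on the normal, and rational normals are pinned.

For this reason, in Section \ref{secgeneral} we replace the convergence of the curvatures with two one-sided conditions, and we prove a stability theorem for convex sets under these conditions. We verify them in Section \ref{secfrac}. The constant $c$ is the largest speed of a flat interface among all unimodular lattices. No normal moves faster, and every normal can be approximated by normals that move almost as fast. As in \cite{cdnp}, it is essential that the test sets are allowed to vary along the sequence. Section \ref{seclarge} deals with $s\ge1$, where the relevant mechanism is convex hull peeling.

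Several tools are borrowed. Lemma \ref{conc} is an exponential version of an argument of Aldous \cite{al}. The use of a cell problem together with concentration is modeled on the work of Calder and Smart \cite{calder} on random peeling, and Minkowski's theorem enters as in \cite{bl}. The regularization in Section \ref{secgeneral} combines the averaging of convex bodies over rotations \cite{sch} with the mollification of subsolutions used by Krylov \cite{kr}. Section \ref{seclarge} uses sliding paraboloids as in \cite{sa}. It is related to the count of the convex layers of the grid, due to Har-Peled and Lidick\'y \cite{hl} for $d=2$ and to Yan \cite{yan} in general.

We do not treat coarsening from random initial data, which is also studied in \cite{aclpp,cmj}. The scaling limits of nonconvex droplets and of the case $s\ge1$ remain open, and for $s=1$ our two bounds on $\tau_n$ differ by a power of $\log n$.

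\section{The dynamics as a nonlocal curvature flow}\label{secaxioms}

Throughout the paper $d\ge2$, balls are closed, and $x=(x',x_d)\in\R^{d-1}\times\R$. The letter $C$ denotes constants that may depend on $d$, $s$ and the fixed macroscopic data, but not on the large parameters $n$, $r$, $D$. An event holds \emph{with high probability} if its probability tends to $1$ as $n\to\infty$.

\subsection{Axioms of the discrete curvature}

We identify a spin configuration with the set $A\subset\Z^d$ of its positive spins. The opposite of the local field at $x$ is
\[
\HH(x,A):=\sum_{v\in\Z^d\setminus\{0\}}\frac{e_A(x,v)}{|v|^{d+s}},\qquad
e_A(x,v):=1-\chi_A(x+v)-\chi_A(x-v).
\]
Thus a pair $x\pm v$ counts positively if both points are outside $A$, and negatively if both are inside. Two properties are immediate.
\begin{itemize}
\item[(M)] If $A\subset A'$, then $\HH(x,A')\le\HH(x,A)$.
\item[(T)] $\HH(x+y,A+y)=\HH(x,A)$ for all $y\in\Z^d$.
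\end{itemize}

In the zero temperature Glauber dynamics, the sites carry independent Poisson clocks of rate one. When its clock rings, $x$ is removed from $A$ if $\HH(x,A)>0$, is added if $\HH(x,A)<0$, and is left unchanged otherwise. By (M), evolutions driven by the same clocks preserve inclusions.

Let $A_0=\Z^d\cap K$ with $K$ compact and convex. If $x\notin A_0$, no pair $x\pm v$ lies in $A_0$, and so $\HH(x,A_0)>0$. By (M), no site is ever added. Hence $A_t$ is a decreasing Markov chain, in which every \emph{removable} site, that is, every $x\in A_t$ with $\HH(x,A_t)>0$, is removed at rate one. We denote by $t_x$ the removal time of $x$.

\begin{remark}
The rule for ties plays no role. Any rule gives an evolution lying between the chain above and the chain that removes $x$ when $\HH(x,A)\ge0$. The proofs of our lower bounds on removal times apply to the latter without changes.
\end{remark}

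\subsection{Estimates on removal times}

\begin{lemma}\label{conc}
Consider a chain on the subsets of a finite set, in which removable sites are removed at rate one. Assume that a site removable from $A$ is removable from every subset of $A$ containing it. Let $\sigma$ be the first time at which all the sites of a given set have been removed, and let $m:=\EE\sigma$. If $m=\infty$, then $\sigma=\infty$ almost surely. Otherwise, $\PP(\sigma\le t)$ for $t\le m$ and $\PP(\sigma\ge t)$ for $t\ge m$ are at most
\[
\exp\Big(-\frac{(t-m)^2}{4\max\{t,m\}}\Big).
\]
\end{lemma}

\begin{proof}
If some admissible sequence of removals achieves the goal, it is enough to wait for the corresponding clocks to ring in order, and so $m<\infty$. In this case let $f(A)$ be the mean of $\sigma$ starting from $A\subset A_0$; it is nondecreasing in $A$. If $y$ is removable, waiting for its clock shows that $\Delta_y:=f(A)-f(A\setminus\{y\})\in[0,1]$. Conditioning on the first jump gives $\sum_y\Delta_y=1$ whenever $f(A)>0$. Hence $\sum_y(e^{-\lambda\Delta_y}-1)\le-\lambda+\lambda^2$ for $|\lambda|\le1$, so that $\exp(\lambda f(A_t)+(\lambda-\lambda^2)t)$, stopped at $\sigma$, is a supermartingale. It follows that $\EE e^{(\lambda-\lambda^2)\sigma}\le e^{\lambda m}$. We conclude by Markov's inequality with $\lambda=(t-m)/(2\max\{t,m\})$.
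\end{proof}

\begin{lemma}\label{gron}
Let $\sigma$ be a stopping time and $Y\subset A_0$. Let $\omega\ge0$ and $\varphi>0$ be such that, for every $y\in Y$:
\begin{itemize}
\item[(a)] at times $t<\sigma$, if $y$ is removable then $\sum_{\xi\notin A_t}\omega(y,\xi)\ge1$;
\item[(b)] $\sum_\xi\omega(y,\xi)\varphi(\xi)\le M\varphi(y)$;
\item[(c)] $\varphi(\xi)\ge1$ whenever $\xi\notin Y$ and $\omega(y,\xi)>0$.
\end{itemize}
Then $\PP(t_y\le t\wedge\sigma)\le e^{Mt}\varphi(y)$ for all $y\in Y$.
\end{lemma}

\begin{proof}
Set $p_y(t):=\PP(y\notin A_{t\wedge\sigma})$. By (a), $p_y(t)\le\int_0^t\sum_\xi\omega(y,\xi)p_\xi$ for $y\in Y$. By (b) and (c), the function $g:=\max\{1,\max_Yp_y/\varphi(y)\}$ satisfies $g(t)\le1+M\int_0^tg$, and Gronwall's lemma applies.
\end{proof}

\subsection{Evolution of balls}

In this subsection, the modulus of a site denotes its distance from an arbitrary fixed center, taken as the origin. Let $r\ge3$ and $0<w\le\frac12$. For a site $y$ with $r/2\le|y|\le r$ we set $\nu:=y/|y|$ and
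\[
\ell:=\min\{|v|:\ v\in\Z^d\setminus\{0\},\ |v\cdot\nu|\le w\},\qquad
\omega(y,\xi):=\min\Big\{1,\Big(\frac{\ell}{|\xi-y|}\Big)^{d+s}\Big\}.
\]
Moreover, we set $\gamma:=\ell^{1+s}\Gamma/w$, where
\[
\Gamma:=r^{-s}\ \text{ if }s<1,\qquad \Gamma:=\frac{\log r}r\ \text{ if }s=1,\qquad \Gamma:=\frac{(rw)^{(1-s)/2}}r\ \text{ if }s>1.
\]

\begin{lemma}\label{pack}
There exists $\gamma_0\in(0,1)$ such that, if $\gamma\le\gamma_0$, the following hold.
\begin{itemize}
\item[(i)] If $y$ is removable from $A$, then $\sum_{\xi\notin A,\ |\xi|\le|y|+2w}\omega(y,\xi)\ge\frac12$.
\item[(ii)] For every interval $I$ of length $b\ge w$ and every $q_0\ge0$,
\[
\sum_{|\xi|\in I,\ |\xi-y|\ge q_0}\omega(y,\xi)\le C\,\frac bw\min\Big\{1,\Big(\frac\ell{q_0}\Big)^{1+s}\Big\}+C\gamma.
\]
\item[(iii)] $\sum_{|\xi|\le|y|+2w}\omega(y,\xi)\,e^{(|\xi|-|y|)/w}\le C$.
\end{itemize}
\end{lemma}

\begin{proof}
In all three cases $\gamma\le1$ implies $\ell^2\le rw$. Two sites in a slab of width $w$ orthogonal to $\nu$ are at distance at least $\ell$, so their projections on $\nu^\perp$ are at distance at least $\ell/2$. Hence, for $q\ge\ell$ and for every interval $I'$,
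\begin{equation}\label{count}
\#\{v\in\Z^d:\ |v|\le q,\ v\cdot\nu\in I'\}\le C\Big(\frac q\ell\Big)^{d-1}\Big(1+\frac{|I'|}w\Big).
\end{equation}
We also use
\begin{equation}\label{sphere}
v\cdot\nu\le|y+v|-|y|\le v\cdot\nu+|v|^2/r.
\end{equation}
Set $\mu(q):=\min\{q^2/r,q\}$. The sum of $q^{-1-s}\mu(q)$ over dyadic $q\ge\sqrt{rw}$ is at most $C\Gamma$.

Let $G$ be the set of sites with $|\xi|\le|y|+2w$. By \eqref{sphere}, a vector $v$ realizing $\ell$ satisfies $y\pm v\in G$. If instead both $y\pm v\notin G$, then $|v|>\sqrt{rw}$ and $|v\cdot\nu|\le\mu(|v|)$. By \eqref{count}, such vectors contribute at most $C\ell^{1-d}\Gamma/w=C\gamma\ell^{-d-s}$ to $\HH(y,G)$. Thus $\HH(y,G)\le-\ell^{-d-s}$ if $\gamma_0$ is small. Since
\[
\HH(y,A)\le\HH(y,G)+2\sum_{\xi\in G\setminus A}|\xi-y|^{-d-s},
\]
we get (i).

If $|v|\le q$ and $|y+v|\in I$, then by \eqref{sphere} $v\cdot\nu$ lies in an interval of length $b+2\mu(q)$. We apply \eqref{count} and sum over dyadic $q\ge\max\{q_0,\ell\}$. Since $\mu(q)\le w$ for $q\le\sqrt{rw}$, this gives (ii). Finally, (iii) follows by summing (ii), with $q_0=0$, over consecutive intervals of length $w$.
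\end{proof}

By Minkowski's theorem, $\ell\le Cw^{-1/(d-1)}$ for every $\nu$. Therefore, for large $r$, the condition $\gamma\le\gamma_0$ holds at all sites $y$ if $w=w_r$, where, for a large constant $M_0$,
\begin{equation}\label{wr}
w_r:=M_0\,r^{-s\alpha}\ \ (s<1),\qquad
w_r:=M_0\Big(\frac{\log r}r\Big)^{\frac{d-1}{d+1}}\ \ (s=1),\qquad
w_r:=M_0\,r^{-\frac{d-1}{d+1}}\ \ (s>1).
\end{equation}

\begin{proposition}[Uniform bound on balls]\label{balls}
There exists $C_0$ with the following property. Let $r$ be large, let $A_0\supset\Z^d\cap B_r$, and let $t,\lambda\ge2$ be such that $b:=w_r(C_0t+\lambda)\le r/4$. Then $A_t\supset\Z^d\cap B_{r-b}$ with probability at least $1-Cr^de^{-\lambda}$.
\end{proposition}

\begin{proof}
Let $w=w_r$, and let $\sigma$ be the first removal time in $B_{3r/4}$. Before $\sigma$, the sites of $B_{r/2}$ have $\HH\le-2+Cr^{-s}<0$. We apply Lemma \ref{gron} with $Y=\{r/2<|y|\le r-2w\}$, with $\varphi(y)=e^{2-(r-|y|)/w}$, and with the weights $2\omega(y,\xi)$ restricted to $r/2<|\xi|\le|y|+2w$. Its assumptions follow from Lemma \ref{pack}(i) and (iii), with some $M=C_0$. By a union bound, outside an event of probability $Cr^de^{-\lambda}$, no site of $B_{r-b}\supset B_{3r/4}$ is removed by time $t\wedge\sigma$. In particular $\sigma>t$.
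\end{proof}

\section{Convergence of discrete curvature flows}\label{secgeneral}

In this section and in the next one, $s\in(0,1)$ and $z=1+s\alpha$. Let $G$ be a convex body, with support function $h_G$. If $G$ has a unique support point $x$ with outer normal $\nu$, its fractional mean curvature at that point is
\begin{equation}\label{frac}
\hs(\nu,G):=\int_{\{v:\ x+v\notin G,\ x-v\notin G\}}\frac{\ud v}{|v|^{d+s}}
=\frac2s\int_{\{e\in\mathbb S^{d-1}:\ e\cdot\nu<0\}}\varrho(e)^{-s}\ud e,
\end{equation}
where $\varrho(e):=\max\{a\ge0:x+ae\in G\}$. For smooth $G$ this is the usual principal value. We define the flow \eqref{flow} through inner barriers.

\begin{definition}
Let $c>0$. A \emph{subflow} is a family $(F_t)_{t\in[0,t_1]}$ of convex bodies with positive principal radii, whose support function is smooth in $(\nu,t)$ and satisfies
\[
\partial_th_{F_t}(\nu)<-c\,\hs(\nu,F_t)^\alpha.
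\]
The \emph{arrival time} of the flow \eqref{flow} starting from a convex body $K$ is
\[
U(x):=\sup\{t:\ x\in\Int F_t\text{ for a subflow with }F_0\subset\Int K\},\qquad\sup\emptyset:=0.
\]
\end{definition}

The function $U$ is lower semicontinuous. A homothety of ratio $\lambda$, with time multiplied by $\lambda^z$, maps subflows to subflows.

\begin{remark}\label{classical}
If \eqref{flow} has a smooth uniformly convex solution $K_t$ with $K_0=K$, then $U=t$ on $\partial K_t$. Indeed, slightly contracted and accelerated copies of $K_t$ are subflows. Conversely, a subflow starting in $\Int K$ cannot touch $\partial K_t$, by the monotonicity of $\hs$. In particular, for $K=B_1$,
\[
U(x)=\frac{1-|x|^z}{z\,c\,\hs(e_d,B_1)^\alpha}.
\]
\end{remark}

\begin{definition}\label{conv}
The dynamics is \emph{consistent} with \eqref{flow} if the following two conditions hold.
\begin{itemize}
\item[(I)] For every subflow on $[0,t_1]$, if $A_0=\Z^d\cap nF_0$, then $A_{n^zt_1}\supset\Z^d\cap nF_{t_1}$ with high probability.
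\item[(O)] Let $G$ be a convex body with a unique support point of normal $\nu$, and let $0<H_0<\hs(\nu,G)$. There exists $\delta_0>0$ such that, for every $\delta<\delta_0$ and every translate $G'$ of $G$, if $A_0=\Z^d\cap nG'$, then with high probability
\[
n^{-1}A_{n^z\delta}\subset\{x:\ x\cdot\nu\le h_{G'}(\nu)-cH_0^\alpha\delta\}.
\]
\end{itemize}
\end{definition}

\begin{theorem}\label{general}
Assume (I) and (O). Let $K$ be a convex body and $A_0=\Z^d\cap nK$. Then $U$ is continuous, the sets $\{U\ge t\}$ are convex, and
\begin{equation}\label{limit}
\max_{x\in A_0}\big|n^{-z}t_x-U(x/n)\big|\to0\qquad\text{in probability.}
\end{equation}
\end{theorem}

\begin{proof}
Let $E(t)$ be the intersection of all closed half-spaces that contain $n^{-1}A_{n^zt}$ with high probability. The sets $E(t)\subset K$ are compact, convex and nonincreasing. By compactness, for every $\e>0$,
\begin{equation}\label{upper}
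n^{-1}A_{n^zt}\subset E(t)+B_\e\qquad\text{with high probability.}
\end{equation}
By (I), $\{U>t\}\subset E(t)$. We will show that $E(t)\subset\{U\ge t\}$.

\emph{Step 1.} Fix $t_1>0$ with $E(t_1)\ne\emptyset$, and $0<\eta<\min\{1,t_1\}$. For $t\le t_1$ let $G(t):=E(t)+B_\eta$, with support function $h(\cdot,t)$. Suppose that $G(t)$ has a unique support point of normal $\nu$. For $\e<\eta$, the translate $G(t)-(\eta-\e)\nu$ contains $E(t)+B_\e$. We apply (O) to it, using \eqref{upper}, the Markov property and (M), and then we let $\e\to0$. This gives $h(\nu,t+\delta)\le h(\nu,t)-cH_0^\alpha\delta$ for every $H_0<\hs(\nu,G(t))$ and all small $\delta$. Hence
\begin{equation}\label{weak}
\partial_th(\nu,t)\le-c\,\hs(\nu,G(t))^\alpha\qquad\text{for a.e.\ }(\nu,t).
\end{equation}
Since $h$ is nonincreasing in $t$, this also holds in the sense of distributions. The right-hand side is bounded above by a negative constant depending only on $K$. So $E(t)\subset\Int K$ for $t>0$, and $E(t)$ is empty for large $t$.

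\emph{Step 2.} Let $\psi$ be a smooth probability density on $SO(d)\times(0,\eta)$, compactly supported and concentrated on rotations close to the identity. For $t\le t_1-\eta$ consider the Minkowski average
\[
F_t:=\int\psi(O,t')\,O\,G(t+t')\ud O\ud t'.
\]
Its support function is smooth, and its principal radii are at least $\eta$.

Fix $\nu$. For almost every $(O,t')$ the body $OG(t+t')$ has a unique support point of normal $\nu$, and the support point of $F_t$ is the average of these points. Hence the function $\varrho$ in \eqref{frac} for $F_t$ is at least the average of the corresponding functions for $OG(t+t')$. By the reverse Minkowski inequality for the exponent $-s$, the same is true for $(\hs)^{-1/s}$. Since $a\mapsto a^{-s\alpha}$ is convex and decreasing, Jensen's inequality and \eqref{weak} give
\[
\partial_th_{F_t}(\nu)\le-c\int\psi(O,t')\,\hs(\nu,OG(t+t'))^\alpha\ud O\ud t'\le-c\,\hs(\nu,F_t)^\alpha.
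\]
Thus $t\mapsto F_{(1+\eta)t}$ is a subflow. If the rotations are close enough to the identity, then $F_0\subset K+B_{2\eta}$ and $F_{t_1-\eta}\supset E(t_1)+B_{\eta/2}$.

Let $x\in E(t_1)\subset\Int K$ and $\lambda<1$. For small $\eta$, the homothety of center $x$ and ratio $\lambda$ maps $F_0$ into $\Int K$. Therefore $U(x)\ge\lambda^z(t_1-\eta)/(1+\eta)$. Letting $\eta\to0$ and $\lambda\to1$, we get $U(x)\ge t_1$.

\emph{Step 3.} It follows that $\{U\ge t\}=\bigcap_{t'<t}E(t')$ is compact and convex for $t>0$. So $U$ is bounded and continuous. Fix $\e>0$. By \eqref{upper}, $n^{-1}A_{n^zt}\subset\{U>t-\e\}$ with high probability. The compact set $\{U\ge t+\e\}$ is covered by finitely many sets $\Int F_{t'}$ with $t'>t$, coming from subflows that start in $\Int K$. By (I), its points in $n^{-1}\Z^d$ survive up to time $n^zt$ with high probability. Applying these two facts to finitely many multiples $t$ of $\e$, we obtain \eqref{limit}.
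\end{proof}

\section{Convergence of the Glauber dynamics for $s<1$}\label{secfrac}

\subsection{The cell problem}

Given a small number $\theta>0$, which represents the driving curvature, we set
\[
\rho:=\theta^{-1/(d+s)},\qquad u:=\rho^{1-d}=\theta^\alpha,\qquad S_\theta v:=(v'/\rho,\,v_d/u).
\]
For $O\in SO(d)$, the map $S_\theta O$ has determinant one. We call it a system of \emph{microscopic coordinates} with vertical direction $O^{-1}e_d$. If $v\in\Z^d\setminus\{0\}$ has microscopic coordinates $\hat v$ with $\hat v'\neq0$, then
\begin{equation}\label{coupling}
\theta^{-1}|v|^{-d-s}=|\hat v'|^{-d-s}\Big(1-\frac{u^2\hat v_d^2}{|v|^2}\Big)^{\frac{d+s}2}.
\end{equation}

For large $D>0$ we set
\[
R:=D^{2d},\qquad W:=R^{d+1}D^2,\qquad Q:=[-R,R]^d,\qquad\Omega:=\{|y'|\le W,\ -D\le y_d\le D^2\}.
\]
Let $\LL_D$ be the class of unimodular lattices that have no nonzero vector shorter than $1/D$, and no nonzero vector $v\in Q$ with $v'=0$.

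\begin{definition}
Let $\Lambda\in\LL_D$. The \emph{cell dynamics} starts from $\Lambda\cap\{y_d\ge-D\}$. Only the sites of $\Omega$ are updated, and such a site $y$ is removable if
\[
\HH_\Lambda(y,A):=1+\sum_{v\in\Lambda\cap Q\setminus\{0\}}|v'|^{-d-s}e_A(y,v)>0.
\]
We denote by $m_D(\Lambda)\in(0,\infty]$ the mean removal time of the origin, and we set
\begin{equation}\label{kappa}
\kappa:=\liminf_{D\to\infty}\ \inf_{\Lambda\in\LL_D}\frac{m_D(\Lambda)}D.
\end{equation}
\end{definition}

Lemma \ref{conc} applies to the cell dynamics. By Minkowski's second theorem, a unimodular lattice with no nonzero vector shorter than $1/(2D)$ has covering radius at most $CD^{d-1}$. Hence, for such a lattice,
\begin{equation}\label{boxes}
\#(\Lambda\cap P)\le C|P|\qquad\text{for every box $P$ whose sides are at least }D^d.
\end{equation}
Summing over dyadic shells, we get in particular
\begin{equation}\label{tail}
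\sum_{v\in\Lambda,\ |v'|\ge R/2,\ |v_d|\le2D^2}|v'|^{-d-s}\le CD^dR^{-1-s}\le C/D.
\end{equation}

\begin{lemma}\label{finite}
We have $\kappa<\infty$.
\end{lemma}

\begin{proof}
Fix $L$ with $\sum_{v\in L\Z^{d-1}\setminus\{0\}}|v|^{-d-s}\le\frac12$. Let $\Lambda$ be generated by $Le_1,\dots,Le_{d-1}$ and $\sqrt2Le_1+L^{1-d}e_d$. It consists of horizontal rows, and it belongs to $\LL_D$ for large $D$.

Let $N(y)$ be the set of sites $\xi\in y+Q$ with $\xi_d<y_d$. For $y\in A\cap\Omega$ we have
\[
\HH_\Lambda(y,A)\ge\tfrac12-2\sum_{\xi\in A\cap N(y)}|\xi'-y'|^{-d-s}.
\]
So, if $y$ is not removable, then $\sum_{\xi\in A\cap N(y)}\omega(y,\xi)\ge1$, where $\omega(y,\xi):=4\min\{1,|\xi'-y'|^{-d-s}\}$. Therefore $q_y(t):=\PP(y\in A_t)$ satisfies
\[
q_y'\le-q_y+\sum_{\xi\in N(y)}\omega(y,\xi)\,q_\xi.
\]
The sum of $\omega(y,\cdot)$ over each row is at most $C$. Hence there is $\lambda$, independent of $D$, such that $\sum_{\xi\in N(y)}\omega(y,\xi)e^{\lambda(\xi_d-y_d)}\le\frac12$.

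Consider the sites reached from the origin by steps $y\to\xi\in N(y)$. Those with $y_d\ge-D$ satisfy $|y'|\le CRD$, so they lie in $\Omega$; the others have $q_y=0$. By induction on the rows, $q_y(t)\le e^{\lambda(y_d+D)-t/2}$ at all these sites. Thus $m_D(\Lambda)\le2\lambda D+2$.
\end{proof}

The next lemma says that every lattice appears, approximately, near every normal direction.

\begin{lemma}\label{dense}
Let $\Lambda$ be a unimodular lattice and $e$ a unit vector. There exist $O_\theta\in SO(d)$ and $g_\theta\in SL_d(\R)$ such that $S_\theta O_\theta\Z^d=g_\theta\Lambda$, with $O_\theta^{-1}e_d\to e$ and $g_\theta\to\mathrm{Id}$ as $\theta\to0$.
\end{lemma}

\begin{proof}
By the Howe--Moore theorem \cite{hm}, the action of $SL_d(\R)$ on the space of unimodular lattices is mixing. In particular, if $\mathcal U_1,\mathcal U_2$ are nonempty open sets of lattices, then $S_\theta\mathcal U_1$ meets $\mathcal U_2$ for all small $\theta$.

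Fix a rotation $O$ with $O^{-1}e_d=e$. By a diagonal argument we find $g,\tilde g\to\mathrm{Id}$, depending on $\theta$, with $S_\theta gO\Z^d=\tilde g\Lambda$. Write $gO=bO_\theta$, where $O_\theta\to O$ is a rotation and $b\to\mathrm{Id}$ is upper triangular. Conjugation by $S_\theta$ does not increase the moduli of the entries of an upper triangular matrix. So $g_\theta:=(S_\theta bS_\theta^{-1})^{-1}\tilde g\to\mathrm{Id}$.
\end{proof}

\subsection{Outer barriers}

\begin{proposition}\label{outer}
Condition (O) holds for every $c>0$ with $c\kappa<1$. Moreover $\kappa>0$, and (O) holds for $c=1/\kappa$.
\end{proposition}

\begin{proof}
Let $c\kappa<1$, and let $G,\nu,H_0$ be as in (O). The choices below are not affected by translations, so we assume $G'=G$. Fix $\e>0$ such that
\[
(1+3\e)H_0<\hs(\nu,G),\qquad\frac{1-2\e}{\kappa+2\e}>c.
\]
By Fatou's lemma there exist $\eta>0$ and a neighborhood of the support point on which
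\begin{equation}\label{drive}
\int_{\{|v|\ge\eta,\ y+v\notin G,\ y-v\notin G\}}\frac{\ud v}{|v|^{d+s}}\ge(1+3\e)H_0.
\end{equation}
Since the support point is unique, for some $\delta_1>0$ the cap $\{y\in G:y\cdot\nu\ge h_G(\nu)-2\delta_1\}$ lies in the interior of this neighborhood.

Choose a large $D$, depending on $\e$, and $\Lambda\in\LL_D$ with $m_D(\Lambda)\le(\kappa+\e)D$. Both remain fixed as $n\to\infty$. Set $T:=(\kappa+2\e)D$ and $\theta:=n^{-s}H_0$. By Lemma \ref{dense}, there are microscopic coordinates, with vertical direction tending to $-\nu$, in which $\Z^d$ becomes $g_n\Lambda$ with $g_n\to\mathrm{Id}$. In these coordinates, let $\zeta(y)$ be the height of $y$ above the lowest point of $nG$.

Let $x\in A_0$ with $\zeta(x)\le\delta_1n/u$. We say that $\xi$ is \emph{late} at time $t_0$ if $\xi\in A_{t_0}$ and $\zeta(\xi)<\zeta(x)-D+1$. Using microscopic coordinates, we set
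\[
\omega(x,\xi):=\min\{1,(3W/|\xi'-x'|)^{d+s}\}.
\]

\emph{Step 1: one time step.} Assume that $\sum_{\xi\text{ late}}\omega(x,\xi)<1$ at time $t_0$. We identify $x+g_n\Lambda$ with $\Lambda$, and we claim that, for large $n$,
\begin{equation}\label{cellout}
\theta^{-1}\HH(y,A)\ge\HH_\Lambda(y,A)\qquad\text{for all }y\in\Lambda\cap\Omega,\ A\subset A_{t_0}.
\end{equation}
By \eqref{coupling}, the finitely many vectors of $\Lambda\cap Q$ contribute $\HH_\Lambda(y,A)-1+o(1)$ to the left-hand side. The vectors of Euclidean length at least $\eta n$ with both $y\pm v\notin nG$ give a Riemann sum for \eqref{drive}. They contribute at least $1+3\e-o(1)$.

It remains to bound the negative terms with $v\notin Q$, for which $y\pm v\in A$. If neither point is late, then $v$ has vertical component at most $2D^2$, and hence horizontal component at least $R/2$. By \eqref{tail}, these terms add up to at most $C/D$ in modulus. By assumption, every late site satisfies $|\xi'-x'|>3W$, so the terms involving a late site add up to at most
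\[
C\sum_{\xi\text{ late}}|\xi'-x'|^{-d-s}\le CW^{-d-s}.
\]
This proves \eqref{cellout} for large $D$.

There are no late sites in $\Omega+Q$, so in this region $A_{t_0}$ is contained in the initial state of the cell dynamics. We run the cell dynamics from time $t_0$ with the same clocks. By \eqref{cellout} and (M), the inclusion is preserved. By Lemma \ref{conc}, we conclude that $x\notin A_{t_0+T}$ outside an event that is independent of the past and has probability at most $p:=\exp(-\e^2D/(4\kappa+8\e))$.

\emph{Step 2: iteration.} By Step 1, the probabilities $q_j(x):=\PP(x\in A_{jT})$ satisfy
\[
q_{j+1}(x)\le p\,q_j(x)+\sum_{\zeta(\xi)<\zeta(x)-D+1}\omega(x,\xi)\,q_j(\xi).
\]
Let $\lambda:=D^{-1/2}$. By \eqref{boxes}, the sum of $\omega(x,\cdot)$ over any horizontal slab of height $D^d$ is at most $D^C$. Hence, for large $D$,
\[
p+\sum_{\zeta(\xi)<\zeta(x)-D+1}\omega(x,\xi)\,e^{\lambda(\zeta(\xi)-\zeta(x))}\le p+D^Ce^{-\sqrt D}\le e^{-\lambda(1-\e)D}.
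\]
Since $\zeta\ge0$ on $A_0$, induction gives $q_j(x)\le e^{\lambda(\zeta(x)-j(1-\e)D)}$ whenever $\zeta(x)\le\delta_1n/u$.

Let $\delta<\delta_0:=\delta_1(\kappa+2\e)H_0^{-\alpha}$ and $j=\lfloor n^z\delta/T\rfloor$. By a union bound, with high probability all the sites with $\zeta\le(1-2\e)Dn^z\delta/T$ have been removed at time $n^z\delta$. Since $un^{z-1}=H_0^\alpha$, this corresponds in $G$ to the depth
\[
\frac{1-2\e}{\kappa+2\e}\,H_0^\alpha\delta>cH_0^\alpha\delta.
\]
The vertical direction tends to $-\nu$, so (O) follows.

If $\kappa=0$, then (O) holds with arbitrarily large $c$, which contradicts Proposition \ref{balls} when $G$ is a ball. Thus $\kappa>0$. The case $c=1/\kappa$ follows by slightly decreasing $c$ and increasing $H_0$.
\end{proof}

\subsection{Inner barriers}

\begin{proposition}\label{inner}
Condition (I) holds for $c=1/\kappa$.
\end{proposition}

\begin{proof}
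Let $(F_t)$ be a subflow. By compactness there exist $\e\in(0,\frac12)$ and $r_0>0$ such that
\[
-\partial_th_{F_t}\ge(1+\e)^3\kappa^{-1}\hs(\cdot,F_t)^\alpha,
\]
and such that each $F_t$ contains a tangent ball of radius $r_0$ at every boundary point. Choose $T\in[\log^2n,2\log^2n]$ with $n^zt_1/T$ an integer, and set $D:=(1+\e)T/\kappa$ and $r:=r_0n$. By (M), the Markov property and a union bound, it suffices to prove the following. If $A_0=\Z^d\cap nF_t$ and $x\in\Z^d\cap nF_{t+n^{-z}T}$, then
\begin{equation}\label{goal}
\PP(t_x\le T)\le e^{-T/C},
\end{equation}
uniformly in $t$ and $x$, for large $n$.

\emph{Step 1: localization.} Let $b:=(C_0+1)w_rT$, and let $\sigma$ be the first time at which a site at distance at least $b$ from $\partial(nF_t)$ is removed. We apply Proposition \ref{balls} to balls of radius $r$ inside $nF_t$, and get $\PP(\sigma\le T)\le Cn^{2d}e^{-T}$. So we may assume that $x$ is at distance less than $b$ from the boundary, and we only need to estimate $\PP(t_x\le T<\sigma)$.

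Let $\nu$ be the outer normal at the boundary point nearest to $x$, and let $o$ be the center of the inner tangent ball of radius $r$ at that point. Set $\theta:=(1+\e)n^{-s}\hs(\nu,F_t)$. We take microscopic coordinates centered at $x$, with vertical direction $-\nu$, and we call $\Lambda$ the resulting lattice. The lower bound on the speed of the subflow gives
\begin{equation}\label{depth}
(D+1)u\le r-|x-o|<b\le CDu.
\end{equation}
Moreover, since $s<1$,
\begin{equation}\label{flat}
\frac{\rho^2}{nu}\le Cn^{-\frac{d(1-s)}{d+s}}.
\end{equation}
Thus $\rho^2/(nu)$ and $u$ are smaller than any negative power of $D$.

\emph{Step 2: degenerate lattices.} Suppose that $\Lambda$ has a nonzero vector shorter than $1/D$. It corresponds to $v\in\Z^d$ with $|v|\le\rho/D$ and $|v\cdot\nu|\le u/D$. We use Lemma \ref{pack} with center $o$ and $w:=2u/D$, on the set
\[
Y:=\{y\in\Z^d:\ r-b<|y-o|\le r-2w,\ |y-x|\le D^4\rho\},
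\]
which contains $x$. By \eqref{flat}, every $y\in Y$ satisfies $|v\cdot(y-o)|\le w|y-o|$. Hence $\ell\le\rho/D$ and $\gamma\le CD^{-s}$.

By Lemma \ref{pack}(ii), the sites $\xi$ with $r-b\le|\xi-o|\le r$ and $|\xi-y|\ge D\rho$ have total weight at most $CD^2D^{-2-2s}+CD^{-s}\le\frac14$. So, by Lemma \ref{pack}(i), assumption (a) of Lemma \ref{gron} holds for the weights $4\omega(y,\xi)$, restricted to
\[
r-b<|\xi-o|\le|y-o|+2w,\qquad|\xi-y|\le D\rho.
\]
We take
\[
\varphi(y):=\exp\Big(2-\frac{r-|y-o|}w+\frac{|y-x|}{D\rho}\Big).
\]
Assumption (b) holds with $M=C$, by Lemma \ref{pack}(iii). Assumption (c) holds because $b/w\le CD^2\le D^3$. By \eqref{depth}, we obtain $\PP(t_x\le T<\sigma)\le e^{CT+2-D^2/2}$, which implies \eqref{goal}.

From now on $\Lambda$ has no nonzero vector shorter than $1/D$. Since $Ru<1$, it has no nonzero vertical vector in $Q$. Thus $\Lambda\in\LL_D$.

\emph{Step 3: comparison of the curvatures.} We claim that, before time $\sigma$,
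\begin{equation}\label{cellin}
y\in\Omega,\quad\HH(y,A)\ge0\qquad\Longrightarrow\qquad\HH_\Lambda(y,A)>0.
\end{equation}

We first bound from above the contribution to $\HH(y,A)$ of the vectors outside $Q$. In this paragraph lengths are measured in the original coordinates. Only the vectors with both $y\pm v\notin A$ matter, and before $\sigma$ the set $A$ contains all the sites of $nF_t$ at distance at least $b$ from the boundary. Fix a small $\eta>0$. The vectors with $|v|>\eta n$ are controlled by a Riemann sum, and contribute at most $n^{-s}(\hs(\nu,F_t)+o(1))$. If $|v|\le\eta n$ and both $y\pm v\notin B_{r-b}(o)$, then \eqref{sphere}, \eqref{depth} and \eqref{flat} give
\[
|v\cdot\nu|\le C\big(D^2u+|v_\perp|^2/n\big),
\]
where $v_\perp$ is the projection of $v$ on $\nu^\perp$. As $v$ is outside $Q$, this forces $|v_\perp|>R\rho$. By \eqref{boxes}, the number of these vectors with $|v_\perp|\le q$ is at most $Cq^{d-1}(D^du+q^2/n)$. Summing over dyadic $q$ between $R\rho$ and $\eta n$, we see that they contribute at most $C\theta/D+C\eta^{1-s}n^{-s}$. Altogether, for small $\eta$ and large $n$, the vectors outside $Q$ contribute at most $(1-\e/2)\theta$.

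We now pass to the vectors $v\in\Lambda\cap Q$, in microscopic coordinates. By \eqref{coupling}, their couplings divided by $\theta$ equal $(1-\beta_v)|v'|^{-d-s}$. Here $0\le\beta_v\le CR^2u^2$, and $\beta_v$ depends only on the line spanned by $v$. The vectors with $|v'|\le R^{-2}$ all lie on one line. Indeed, two independent ones would span a planar lattice of covolume at most $C/R$, which contains a nonzero vector of length at most $CR^{-1/2}<1/D$. Let $\beta$ be the value of $\beta_v$ on this line, and $\beta=0$ if there are no such vectors. Over the remaining vectors, $\sum|v'|^{-d-s}\le R^C$. Hence the vectors in $Q$ contribute
\[
(1-\beta)\big(\HH_\Lambda(y,A)-1\big)+O(R^Cu^2)
\]
to $\theta^{-1}\HH(y,A)$. Since $\beta$ and $R^Cu^2$ tend to zero, \eqref{cellin} follows.

\emph{Step 4: comparison of the dynamics.} We run the cell dynamics with the same clocks. A site of $\Omega+Q$ is called a \emph{defect} if it is present in the cell dynamics and absent in the Glauber dynamics. By \eqref{depth} and \eqref{flat}, there are no defects at time $0$, and before $\sigma$ there are none with $y_d>D^2$. By \eqref{cellin}, a site $y\in\Omega$ can become a defect before $\sigma$ only when its clock rings and there is already a defect in $y+Q$.

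So, if $x$ becomes a defect by time $T<\sigma$, we can trace defects backwards until we reach $\{|y'|>W\}$. This produces a path from $x$ of $k:=\lfloor W/(dR)\rfloor$ steps in $Q$, along which the clocks ring at decreasing times in $[0,T]$. By \eqref{boxes} and the choice of $W$, such a path exists with probability at most $(CR^dT)^k/k!\le e^{-k}$.

Finally, \eqref{kappa} gives $m_D(\Lambda)\ge(1+\e/2)T$ for large $n$. By Lemma \ref{conc}, the cell dynamics removes $x$ by time $T$ with probability at most $e^{-T/C}$. This proves \eqref{goal}.
\end{proof}

\subsection{The scaling limit}

\begin{theorem}\label{main}
Let $d\ge2$, $s\in(0,1)$ and $z=\frac{d(1+s)}{d+s}$. The constant $\kappa=\kappa(d,s)$ in \eqref{kappa} is positive and finite. Let $K$ be a convex body, and let $U$ be the arrival time of the flow
\[
V=\kappa^{-1}(\hs)^{\frac{d-1}{d+s}}
\]
starting from $K$. Then the Glauber dynamics starting from $\Z^d\cap nK$ satisfies
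\[
\max_{x\in\Z^d\cap nK}\big|n^{-z}t_x-U(x/n)\big|\to0\qquad\text{in probability.}
\]
In particular, $n^{-z}\tau_n\to\max U\in(0,\infty)$ in probability. For $K=B_1$ the droplet stays asymptotically round, and the limit of $n^{-z}\tau_n$ is $\kappa\,z^{-1}\hs(e_d,B_1)^{-\alpha}$.
\end{theorem}

\begin{proof}
By Lemma \ref{finite} and Propositions \ref{outer} and \ref{inner}, we have $0<\kappa<\infty$, and the dynamics is consistent with \eqref{flow} for $c=1/\kappa$. The claims follow from Theorem \ref{general} and Remark \ref{classical}.
\end{proof}

\section{The lifetime of droplets for $s\ge1$}\label{seclarge}

An extreme point $x$ of the convex hull of a finite set $A$ is always removable, because no pair $x\pm v$ lies in $A$. For $s>1$ this observation already gives the correct order of the lifetime.

\begin{proposition}\label{peel}
Let $s>0$ and $A_0=\Z^d\cap B_n$. Then the mean lifetime of the droplet is at most $Cn^{2d/(d+1)}$.
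\end{proposition}

\begin{proof}
Let $B'_a$ denote the ball of radius $a$ in $\R^{d-1}$. For $A\subset A_0$ and $p\in B_2'$ we set
\[
f_A(p):=\min_{x\in A}(x_d-p\cdot x'),\qquad f_\emptyset:=4n,\qquad\Phi(A):=\int_{B'_2}f_A(p)\ud p.
\]
Then $|\Phi|\le Cn$, and $f_A$ does not decrease when sites are removed.

Let $w:=\e n^{-\frac{d-1}{d+1}}$. We call $p\in B_2'$ \emph{bad} if $\operatorname{dist}(p\cdot v',\Z)\le w$ for some $v'\in\Z^{d-1}$ with $0<|v'|\le\sqrt{2nw}$. Each $v'$ accounts for a set of measure at most $Cw$. So the bad slopes have measure at most $Cw(nw)^{(d-1)/2}=C\e^{(d+1)/2}$. We fix $\e<1$ so that this is at most $|B_1'|/2$.

Let $A\ne\emptyset$. For $a\in B_1'$, let $x(a)$ be the lexicographically first minimizer on $A$ of $x_d-|x'|^2/(2n)+a\cdot x'$, and set $p(a):=x'(a)/n-a\in B_2'$. Minimality gives $(a-\tilde a)\cdot(x'(a)-x'(\tilde a))\le0$, and hence $|p(a)-p(\tilde a)|\ge|a-\tilde a|$. The map $p$ is therefore injective and piecewise isometric, and its image has measure $|B_1'|$.

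Minimality also gives
\[
v_d-p(a)\cdot v'\ge\frac{|v'|^2}{2n}\qquad\text{for all }v\in A-x(a).
\]
If $p(a)$ is not bad, the left-hand side exceeds $w$ for all such $v\ne0$. Thus $x(a)$ is an extreme point, and its removal increases $f_A(p(a))$ by at least $w$. It follows that $\Phi(A_t)$ has drift at least $w|B_1'|/2$ as long as $A_t\neq\emptyset$. By Dynkin's formula, the mean lifetime is at most $Cn/w$.
\end{proof}

\begin{theorem}\label{larges}
Let $d\ge2$ and let $K$ be a convex body. There exists $C=C(d,s,K)$ such that, with high probability,
\begin{align*}
C^{-1}n^{\frac{2d}{d+1}}&\le\tau_n\le Cn^{\frac{2d}{d+1}}&&\text{if }s>1,\\
C^{-1}n^{\frac{2d}{d+1}}(\log n)^{-\frac{d-1}{d+1}}&\le\tau_n\le Cn^{\frac{2d}{d+1}}&&\text{if }s=1.
\end{align*}
\end{theorem}

\begin{proof}
By (M), it is enough to consider a ball contained in $nK$ and a ball containing $nK$, both with radius $r$ comparable to $n$. The lower bounds follow from \eqref{wr} and Proposition \ref{balls}, with $t$ and $\lambda$ equal to small multiples of $r/w_r$. The upper bounds follow from Proposition \ref{peel} and Lemma \ref{conc}.
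\end{proof}

Theorems \ref{main} and \ref{larges} prove \eqref{exponent}. By (M), the same exponent holds for every initial droplet, convex or not, that lies between two balls of radius comparable to $n$.

\end{document}
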